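# Every algebraic number in $[0,1)$ is the codegree Turán density of a single hypergraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ and every real algebraic number $\alpha\in[0,1)$, we prove that some single $k$-uniform hypergraph has codegree Turán density exactly $\alpha$. The rational case proves a conjecture of Gao, Pikhurko, Rong and Sun.

## 1. Introduction

The minimum codegree $\delta_{k-1}(G)$ of a $k$-graph $G$ is the least number of edges containing a $(k-1)$-set. For a family $\mathcal F$, let $\mathrm{coex}(n,\mathcal F)$ be its maximum over $\mathcal F$-free $k$-graphs on $n$ vertices. The *codegree Turán density* is $\gamma(\mathcal F)=\lim \mathrm{coex}(n,\mathcal F)/n$. Mubayi and Zhao [13] proved that this limit exists and asked which values it takes. The best previous results are as follows.

* **Infinite families** attain every real number in $[0,1)$. This is due to Li and Liu, and to Lin and Zhou [11] together with Gao, Pikhurko, Rong and Sun [7]. See [7] for the history.
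* **Finite families** attain every rational number in $[0,1)$, by Gao, Pikhurko, Rong and Sun [6]. They conjectured that a single $k$-graph suffices [6, Conjecture 1.2].
* **Single hypergraphs** are less well understood. Exact values include $1/2$ for the Fano plane [12], $1/3$ for $F_{3,2}$ [4], $1/4$ for $K_4^-$ [5], and the numbers $1-1/r$ [10]. Arbitrarily small positive values occur [14]. Xiao and Yang [16] showed that each real number field is generated by some single-hypergraph densities arbitrarily close to $1$.

**Theorem 1.** *For every $k\ge3$ and every real algebraic $\alpha\in[0,1)$, there is a $k$-graph $F$ with $\gamma(F)=\alpha$.*

To my knowledge, it was not known that single-hypergraph densities are dense in $[0,1)$, nor that finite families attain all algebraic numbers in this interval.

The natural way to turn a family into one hypergraph is to take a categorical product, as in [14, 16]. The difficulty is to show that the extremal construction still avoids the product. This is a statement of Hedetniemi type, and such statements can fail [15]. We prove two rigidity lemmas, in the spirit of Greenwell and Lovász [8], saying that certain colourings of a product depend on only one coordinate. The colourings come from the cyclic three-part construction that is extremal for $F_{3,2}$ [2, 4].

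Sections 2–4 treat $k=3$ and $0<\alpha<1/2$. Section 5 raises the uniformity, and Section 6 finishes the proof. Besides standard tools, we use the hypergraph limit theorem [3] and the multiplicativity of the directed triangle [9]. Both are stated where needed.

## 2. Templates and schemes

A *template* $T$ is a finite nonempty set with a collection of 3-element multisets, called edges. Put $N(x,y)=\{z:xyz\text{ is an edge}\}$, allowing $x=y$, and $\delta(T)=\min_{x,y}|N(x,y)|$. The digraph $D(T)$ has an *arc* $x\to y$ when $xxy$ is an edge. Subtemplates are induced. Homomorphisms send edges to edges, and a *copy* of a 3-graph is an injective homomorphism from it. A triple in a product of templates is an edge if all its projections are edges.

A template is *total* if every $N(x,y)$ is nonempty. In that case $D(T)$ has a directed cycle. It is *$c$-dense* if, for some probability weighting, every $N(x,y)$ has weight greater than $c$. A nonempty set $C$ is *closed* if $N(x,y)\subseteq C$ for all $x,y\in C$.

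A *lift* of $T$ is a 3-graph with a homomorphism to $T$ that is a union of subgraphs, called blocks, such that:

* any two blocks share at most one vertex;
* each block is a single edge or is mapped injectively.

**Proposition 2.** *Let $G_j$ be 3-graphs with $|G_j|\to\infty$ and $\delta_2(G_j)\ge\rho|G_j|$, and let $\rho'<\rho$. For every large $n$ there is an $n$-vertex template $T$ with $\delta(T)\ge\rho'n$, each of whose lifts is contained in some $G_j$.*

*Proof.* By Elek and Szegedy [3], after passing to a subsequence there is a symmetric measurable $U:[0,1]^6\to[0,1]$ with the following property. Choose independent uniform $x_i,x_{ij}\in[0,1]$, and independently make each triple $ijl\subseteq[n]$ an edge with probability $U(x_i,x_j,x_l,x_{ij},x_{il},x_{jl})$. The resulting 3-graph $H$ is the limit in distribution of the subgraph induced by $n$ random vertices.

For a 3-graph $K$ on $[r]$, let $f_K(x_1,\dots,x_r)$ be the conditional probability that $K\subseteq H$. Write $f$ for this function when $K$ is an edge. By concentration, $\delta_2(H)\ge(\rho-o(1))n$ with probability $1-o(1)$. The law of large numbers then gives $\int f(x,y,z)\,dz\ge\rho$ almost everywhere.

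For $m\ge1$, independently choose $y_{i,m}$ uniformly in the dyadic interval of length $2^{-m}$ containing $x_i$. Call $\{x_i,y_{i,1},y_{i,2},\dots\}$ the $i$th *cloud*. Every finite tuple of distinct cloud points has an absolutely continuous law. Lebesgue's density theorem and the strong law give the following almost surely.

**(a)** If $f_K$ is positive on a tuple of distinct cloud points containing $x_i$, then it stays positive on replacing $x_i$ by $y_{i,m}$, for a density-one set of $m$.

Let $N_{i,m}=\{z:f(x_i,y_{i,m},z)>0\}$. We claim that, with probability $1-e^{-\Omega(n)}$, there is a set $Z_i$ of points of the other clouds such that:

**(b)** the set $J_i=\{j:x_j\in Z_i\}$ has size at least $\rho'n$, and for $j\in J_i$ we have $y_{j,m}\in Z_i$ for a density-one set of $m$;

**(c)** every finite subset of $Z_i$ lies in $N_{i,m}$ for a set of $m$ of positive upper density.

This event is analytic, hence measurable, so we may condition on the $i$th cloud. Let $g$ be the weak $L^2$ limit of $1_{N_{i,m}}$ along an ultrafilter containing all density-one sets. Then $Z=\{g>0\}$ has measure at least $\rho$. Let $Z_i$ consist of the points of the other clouds lying in $Z$. Property (b) follows from Hoeffding's inequality and the argument for (a).

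For (c), let $B\subseteq[0,1]^s$ consist of the tuples belonging to $N_{i,m}^s$ for only a density-zero set of $m$. The measure of $B\cap N_{i,m}^s$ tends to zero in Cesàro mean, and therefore along the ultrafilter. Hence $\int_Bg^{\otimes s}=0$. Thus $B\cap Z^s$ is null for every $s$, which proves the claim.

Fix an outcome satisfying (a)–(c) for all $i$, with $\delta_2(H)\ge\rho'n$. We may also assume that tuples of distinct cloud points avoid the countably many null sets defined by finite conjunctions of conditions $f_K>0$, and that $f_K>0$ at every copy of $K$ in $H$. Obtain $T$ from $H$ by adding the edges $iij$ for $j\in J_i$.

We construct arbitrarily large finite subsets $S_i\ni x_i$ of the clouds such that:

* $f_K>0$ on every transversal of the sets $S_i$ indexed by a copy of $K$ in $H$;
* for $j\in J_i$, we have $S_j\subseteq Z_i$, and $f>0$ on any two distinct points of $S_i$ together with a point of $S_j$.

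Start with $S_i=\{x_i\}$. When we add $y_{i,m}$ to $S_i$, the conditions involving both $x_i$ and $y_{i,m}$ hold for a set of $m$ of positive upper density, by (c). All other new conditions hold for a density-one set, by (a) and (b). So we can always continue.

Given a lift $F$, map its vertices injectively into the appropriate sets $S_i$. The product of $f_K$ over its blocks $K$ is positive at this tuple, and so has positive integral. Different blocks use disjoint pair variables. This integral is therefore the limiting density of $F$ in $G_j$. ∎

A *scheme* $P$ consists of:

* a template, whose vertices we call *cells*;
* a digraph $\Rightarrow$ on the cells, such that $uuv$ is an edge whenever $u\Rightarrow v$;
* finitely many *forbidden configurations*, which are 3-graphs with vertices labelled by cells.

A map from a template to $P$ is *valid* if it sends edges to edges and arcs to $\Rightarrow$-arcs, and creates no copy of a forbidden configuration. For maps from a product, we count only copies that are injective in every coordinate.

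A 3-graph is *$q$-valid* for $P$ if it has a valid map $\phi$ that is constant on each part of a partition into at most $q$ parts and obeys the *twin rule*: if $xyz$ is an edge and $x,y$ are in the same part, then $\phi(x)\Rightarrow\phi(z)$. Refining the partition preserves this rule.

We say that $\alpha$ *bounds* $P$ if for every $q$ there is a 3-graph $F$ with $\gamma(F)\le\alpha$ that is not $q$-valid for $P$. A family of templates is *$\alpha$-unavoidable* if, for every $\varepsilon>0$, every sufficiently large template $T$ with $\delta(T)\ge(\alpha+\varepsilon)|T|$ has a subtemplate in the family.

**Lemma 3.** *If the product $\Pi$ of a finite $\alpha$-unavoidable family has no valid map to $P$, then $\alpha$ bounds $P$.*

*Proof.* We use the usual random sparse-lift argument. Replace each $u\in\Pi$ by a set $F_u$ of size $t$. Place $\lceil t\log t\rceil$ random blocks over each edge of $\Pi$. Do the same over each coordinatewise injective copy of the underlying 3-graph of a forbidden configuration.

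By Chernoff's inequality and a union bound, with high probability every choice of subsets $F'_u\subseteq F_u$ of size at least $t/q$ contains $\Omega(t\log t)$ blocks over each of these edges and copies. The expected number of pairs of blocks sharing two vertices is $O(\log^2t)$. Delete these blocks to obtain $F$.

If $F$ were $q$-valid, choosing the largest part in each $F_u$ would give a valid map from $\Pi$. On the other hand, $F$ is a lift of every factor. Proposition 2 and unavoidability give $\gamma(F)\le\alpha$. ∎

Fix $0<c<\alpha$. A set $S$ *represents* $X$ if $|N(x,y)\cap S|>c|S|$ for all $x,y\in X$. If $\delta(T)\ge\alpha|T|$, a random $m$-set $S$ represents $S\cup X$ with probability at least $1-(m+|X|)^2e^{-\Omega(m)}$. In particular, every bounded set lies in a bounded total subtemplate.

**Lemma 4.** *Let $c<\alpha<c/(1-c)$. Suppose that the underlying 3-graph of each forbidden configuration of $P$ has codegree density less than $c$, and that:*

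1. *every valid map from a product of $c$-dense templates without proper closed subsets depends on at most one coordinate;*
2. *if $S$ is sufficiently large and represents $S\cup\{v\}$, then a valid map on $S$ has at most one valid extension to $S\cup\{v\}$;*
3. *for each $\varepsilon>0$, no sufficiently large template with $\delta(T)\ge(\alpha+\varepsilon)|T|$ has a valid map.*

*Then $\alpha$ bounds $P$.*

*Proof.* Let $T$ be as in condition 3. We first find a subtemplate with no valid map, of size bounded independently of $\varepsilon$.

Take a large constant $m$. Fix an $m$-set $S_0$ that represents $S_0\cup S$ for at least three quarters of all $m$-sets $S$. For each vertex $v$, choose such an $S=S_v$ that also represents $S_v\cup\{v\}$. By condition 2, a valid map on $S_0$ has at most one valid extension to $B_v=S_0\cup S_v\cup\{v\}$.

Let $r\ge3$ bound the orders of the forbidden configurations. If some map on $S_0$ extended validly to every union of $r$ sets $B_v$, these extensions would fit together into a valid map on $T$. So each map on $S_0$ is blocked by such a union. Combining these unions gives a bounded set $X$ with no valid map.

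Choose a large bounded set $S$ representing $S\cup X$, and let $C$ be a minimal closed subset of the template $S\cup X$. Uniform weights on $C\cap S$ make $C$ a $c$-dense template. It has no proper closed subset, and it contains the underlying 3-graph of every forbidden configuration.

Moreover, $C$ has no valid map. This is clear if $C=S\cup X$. Otherwise take $u\in C$ and $v\in(S\cup X)\setminus C$. Then $N(u,v)$ avoids $C$, so $c|S|<|C\cap S|<(1-c)|S|$. Hence $\delta(C\cap S)>\frac c{1-c}|C\cap S|$, and condition 3 applies.

The templates $C$ obtained this way form a finite $\alpha$-unavoidable family. A valid map from their product would factor through one coordinate, where it would create a forbidden configuration. Combining this with copies of the same 3-graph in the other factors gives a contradiction. Apply Lemma 3. ∎

## 3. Two rigidity lemmas

Let $\mathbf B$ be the template on $\mathbb Z_3$ with edges $\{i,i,i\}$ and $\{i,i,i+1\}$. Let $\mathbf A$ be $\mathbf B$ together with the edge $012$. Thus the edges of $\mathbf A$ are exactly the triples with sum $0$ or $1$. We call the elements of $\mathbb Z_3$ *colours*.

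**Lemma 5.** *A surjective homomorphism $\psi$ from a product of total templates to $\mathbf B$ that has a monochromatic edge depends on only one coordinate.*

*Proof.* By induction it suffices to treat $T\times R$. View $\psi$ as a matrix with rows indexed by $T$. In $\mathbf B$ we have $N(i,i)=\{i,i+1\}$ and $N(i,i+1)=\{i\}$. If row $x$ contains $i$, row $y$ contains $i+1$, and $z\in N(x,y)$, then row $z$ contains $i$, because $R$ is total.

Assume that some row $x$ is nonconstant. By cyclic symmetry, let it contain $0$ and $1$. Some row $y$ contains $2$. Any row $z\in N(x,y)$ contains $1$ and $2$, and any row in $N(x,z)$ contains all three colours.

So we may choose $x$ and columns $r_0,r_1,r_2$ with $\psi(x,r_i)=i$. For any row $y$, put $d_i=\psi(y,r_i)-i$. The two diagonals of a $2\times2$ submatrix have a common neighbour in $T\times R$. Hence, in $\mathbf B$,
$$N(0,1+d_1)\cap N(1,d_0)\ne\emptyset .$$
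This forces $d_1\in\{d_0,2\}$. Likewise $d_{i+1}\in\{d_i,2\}$ for every $i$, so $d_0=d_1=d_2$. Any column can serve as one of the $r_i$. Therefore $\psi(y,r)=f(y)+g(r)$ for some functions $f$ and $g$.

Suppose both are nonconstant. Write $f(e)$ and $g(e')$ for their sums on edges. If $f$ is nonconstant on $e$, or $g$ is nonconstant on $e'$, then some product edge over $(e,e')$ is not monochromatic, so $f(e)+g(e')=1$. By totality, both functions have an edge on which they are nonconstant. It follows that $f(e)+g(e')=1$ for all $e,e'$. This contradicts the existence of a monochromatic edge. ∎

**Lemma 6.** *Every homomorphism $\psi$ to $\mathbf A$ from a product of $\frac13$-dense templates without proper closed subsets depends on at most one coordinate.*

*Proof.* Let $T$ be a factor. Call a function on $T$ *$y$-flat* if it is constant on $N(x,y)$ for each $x$. Every vertex lies in some $N(x,y)$, so every level set of a $y$-flat function has weight greater than $1/3$. This also applies to an ordered pair of $y$-flat functions. Thus all nonconstant $y$-flat functions, if any exist, define the same partition $\mathcal P_y$ into two sides, with weights in $(1/3,2/3)$.

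The function sending $x$ to the side containing $N(x,y)$ is itself nonconstant and $y$-flat. So $y$ either *preserves* the sides, meaning that $N(x,y)$ is always on the side of $x$, or *swaps* them.

**Claim 1.** *No nonconstant function is $y$-flat for every $y$.*

Otherwise each neighbourhood lies in one of two sides $A,B$. Label $(a,b)\in A\times B$ by the side containing $N(a,b)$. Suppose this label is $A$. Then $(a',b)$ has label $A$ for all $a'\in N(a,b)$. For such an $a'$ we have $N(a,a')\subseteq B$, and $(a,b')$ has label $A$ for all $b'\in N(a,a')$.

The same reasoning applies to label $B$. Thus the label of every pair occupies more than half the weight of both its row and its column. All labels are therefore equal, say to $A$. Then $B$ is closed, a contradiction.

**Claim 2.** *If $\mathcal P_y$ exists for every $y$, at least three different partitions occur.*

By Claim 1, we need only exclude exactly two partitions: $\mathcal P$ for $y\in X$ and $\mathcal P'$ for $y\in X'$. An *atom* is a nonempty intersection of a side of each. Call it *big* if its weight exceeds $1/3$. For $x\in X$ and $x'\in X'$, the set $N(x,x')$ lies in a big atom. There are at least three atoms, so some vertex $z$ lies in no big atom. Say $z\in X$.

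Let $x'\in X'$ and $y\in N(z,x')$. Since $z\in N(x',y)$, we have $y\in X'$. Then $x'\in N(z,y)$ lies in a big atom. In particular,
$$N(z,x')\subseteq X'\quad(x'\in X'),\qquad N(z,x)\subseteq X\quad(x\in X).\tag{1}$$
So $\mathcal P=\{X,X'\}$. The set $X'$ is a union of big atoms and has weight less than $2/3$, so it is a single atom.

Let $Y\subseteq X$ be the side of $\mathcal P'$ disjoint from $X'$. It is a big atom, so $z\notin Y$. Take $x\in Y$ and $x'\in X'$. By (1), $x'$ preserves the sides of $\mathcal P'$, so $N(x,x')\subseteq Y\subseteq X$. Thus $x$ swaps the sides of $\mathcal P$, and $N(z,x)\subseteq X'$. This contradicts (1) and proves Claim 2.

Now suppose that $\psi$ depends on two factors $T$ and $R$. Let $Z$ be the product of the others, or a point with one edge if there are none. Consider the matrix with function-valued entries $\psi(x,r,\cdot)$. We use twice that the sumset of two 2-subsets of $\mathbb Z_3$ is all of $\mathbb Z_3$.

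First, the nonconstant columns form a closed set. Indeed, suppose that $\psi(\cdot,s,\sigma)$ and $\psi(\cdot,t,\tau)$ are nonconstant, while column $r\in N(s,t)$ is constant. By totality of $T$ and $Z$, the sum $\psi(y,s,\sigma)+\psi(z,t,\tau)$ then takes at most two values as $y,z$ vary. This is impossible. Hence all columns are nonconstant, and likewise all rows.

Second, for all $y\in T$ and $t\in R$,
$$\text{column }t\text{ is }y\text{-flat, or row }y\text{ is }t\text{-flat}.\tag{2}$$
Otherwise some $\psi(\cdot,t,\tau)$ is nonconstant on some $N(x,y)$, and some $\psi(y,\cdot,\sigma)$ is nonconstant on some $N(r,t)$. Choose $\rho\in N(\sigma,\tau)$. The edges $\{(x,r,\rho),(y,s,\sigma),(z,t,\tau)\}$, with $s\in N(r,t)$ and $z\in N(x,y)$, then realise all three sums.

By (2) and Claim 1, all the partitions $\mathcal P_y$ and $\mathcal P_t$ exist. Given $t,t'\in R$, Claim 2 provides a $y$ for which neither column is $y$-flat. Row $y$ is then both $t$-flat and $t'$-flat, so $\mathcal P_t=\mathcal P_{t'}$. This contradicts Claim 1 for $R$. ∎

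## 4. Uniformity three

### 4.1 Circle schemes and rational values

Let $\Gamma(a,b)$ be the digraph on $\mathbb Z_b$ in which $i$ has out-neighbourhood $\{i+1,\dots,i+a\}$, called its *window*. These digraphs also underlie the construction in [6].

**Lemma 7.** *Let $0<a<b$ and $\emptyset\ne I\subseteq\mathbb Z_b$. There are a nonempty $I'\subseteq I$ and an integer $p\le a|I'|/b$ such that each element of $I$ lies in exactly $p$ windows of elements of $I'$.*

*Proof.* If the window of some element of $I$ misses $I$, take that element and $p=0$. Otherwise repeatedly move to the farthest out-neighbour in $I$. Let $I'$ be a resulting cycle and $p$ its winding number. ∎

Suppose $(a+1)/b<1/3$. Cut the circle $[0,1)$ at the multiples of $1/b$ and of $1/3$. The resulting intervals are the cells of a scheme $P(a,b)$, weighted by length. The cell containing $x$ has *type* $\lfloor bx\rfloor$ and *colour* $\lfloor3x\rfloor$. A triple of cells is an edge if its colours form an edge of $\mathbf B$. We put $u\Rightarrow v$ if their types form an arc of $\Gamma(a,b)$. There are no forbidden configurations.

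Consider a valid map to $P(a,b)$ from a product of total templates. The image of a directed cycle winds around the circle in steps shorter than $1/3$. It therefore uses every colour and has a step within one colour. By Lemma 5, the colour depends only on one factor $T$. Write the product as $T\times R$.

Let $\tau(x,r)\in\{0,\dots,b-1\}$ be the type of $(x,r)$. Put $\omega(x,y)=b$ if $x,y$ have colours $2,0$ respectively, and $\omega(x,y)=0$ otherwise. For arcs $x\to y$ and $r\to s$,
$$1\le\tau(y,s)+\omega(x,y)-\tau(x,r)\le a.\tag{3}$$
Let $g(x)$ be the maximum of $\tau(x,r)$ over a fixed directed cycle of $D(R)$. Taking maxima in (3) gives
$$1\le g(y)+\omega(x,y)-g(x)\le a.\tag{4}$$
In particular, $g$ is a homomorphism $D(T)\to\Gamma(a,b)$.

For rational $\beta\in(0,1/3)$, write $\beta=a/b$ with $b$ large, not necessarily in lowest terms, and put $P_\beta=P(a,b)$. Let $P_{1/3}$ have the three thirds of the circle as cells, all multisets as edges, digraph $\Gamma(1,3)$, and no forbidden configurations.

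**Proposition 8.** *Every rational $\beta\in(0,1/3]$ bounds $P_\beta$.*

*Proof.* Let $\delta(T)>\beta|T|$. Suppose that $X\subseteq T$ is nonempty and that $\phi:D(X)\to\Gamma(a,b)$ has image $I$. Choose one preimage of each element of the set $I'$ in Lemma 7. By averaging, some $v\in T$ is an out-neighbour of more than $p$ of these preimages. Every extension of $\phi$ must send $v$ outside $I$.

Start with one vertex, add such a $v$ for every $\phi$, and repeat $b$ times. We obtain a bounded set whose digraph has no homomorphism to $\Gamma(a,b)$. Enlarge it to a bounded total subtemplate. These subtemplates form a finite $\beta$-unavoidable family.

For $\beta<1/3$, their product has no valid map by (4). For $\beta=1/3$, use the following theorem [9]: if a finite product of digraphs has a homomorphism to the directed triangle, then so does one of its factors. Now apply Lemma 3. ∎

### 4.2 Irrational values

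We first encode an algebraic number by rational quadratic inequalities.

**Lemma 9.** *Let $\theta\in(0,1)$ be algebraic. There are a finite set $\Lambda$, a probability vector $\nu^*$ on $\Lambda$ with entries in $(0,1-\theta)$, and finitely many functions $p_s:\Lambda^2\to[0,1)$ such that:*

1. *$p_s(\ell,\ell)=0$, and the numbers $p_s(\ell,\ell')$ and $p_s(\ell',\ell)$ have rational sum and are both zero or both positive;*
2. *$\sum_{\ell'}p_s(\ell,\ell')\nu^*_{\ell'}=\theta$ for all $s,\ell$;*
3. *for every probability vector $\nu$, some $s$ satisfies $\sum_{\ell,\ell'}p_s(\ell,\ell')\nu_\ell\nu_{\ell'}\le\theta$.*

*Proof.* Choose an integer $K>1/(1-\theta)$, put $L=K/(K-1)$, and take $\varepsilon>0$ small. Let $\sum_{j=0}^df_jX^j$ be the minimal polynomial of $\theta$. Define a rational quadratic map $h:\mathbb R^d\to\mathbb R^d$ by
$$h_j(x)=x_{j+1}-x_1x_j\quad(j<d),\qquad h_d(x)=f_0+\sum_{j\ge1}f_jx_j.$$
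It vanishes at $v=(\theta,\dots,\theta^d)$. Its derivative there is invertible because $\theta$ is a simple root.

Let $\Sigma$ be the simplex with vertices $e_0=0,e_1,\dots,e_d$. Choose a large integer $m$ and a rational vector $\bar v$ such that $z^*=m(v-\bar v)$ is interior to $\Sigma$. Choose a rational matrix $B$ close to $Dh(v)^{-1}$. In the polynomial
$$\bar v_1+z_1/m\ \pm\ \varepsilon m\,\bigl(Bh(\bar v+z/m)\bigr)_j$$
replace each quadratic monomial $z_az_b$ by $z_az'_b$. This gives a rational bi-affine function $g_{j,\pm}(z,z')$, equal to $\theta$ at $(z^*,z^*)$. Its quadratic coefficients are $O(1/m)$. For suitable $m$ and $B$, we therefore have on $\Sigma^2$, in the maximum norm,
$$\bigl|g_{j,\pm}(z,z')-\theta\mp\varepsilon(z_j-z_j^*)\bigr|\le\tfrac\varepsilon2\bigl(\|z-z^*\|+\|z'-z^*\|\bigr).\tag{5}$$

Let $\Lambda=[K]\times\{0,\dots,d\}$, divided into $K$ groups by the first coordinate. On each group, let $\nu^*$ be $1/K$ times the barycentric coordinates of $z^*$. An index $s$ is a choice of $s_\kappa\in[d]\times\{\pm\}$ for each group $\kappa$. Put $p_s=0$ within groups. For $\ell=(\kappa,j)$ and $\ell'=(\kappa',j')$ in different groups, put
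$$p_s(\ell,\ell')=L\bigl(g_{s_\kappa}(e_j,e_{j'})-g_{s_\kappa}(e_j,z^*)+g_{s_{\kappa'}}(e_{j'},z^*)\bigr).$$
These numbers are $L\theta+O(\varepsilon)$, so they lie in $(0,1)$. The last two terms cancel on symmetrisation, which gives assertion 1. Bi-affinity gives assertion 2.

Given $\nu$, let $t_\kappa$ be the mass of group $\kappa$ and $z^\kappa\in\Sigma$ its barycentre. The sum in assertion 3 equals
$$L\sum_{\kappa\ne\kappa'}t_\kappa t_{\kappa'}\,g_{s_\kappa}(z^\kappa,z^{\kappa'}).$$
Choose $s_\kappa=(j,\pm)$ so that $\pm(z^\kappa_j-z^*_j)=-\|z^\kappa-z^*\|$. By (5), the sum is at most $\theta L(1-\sum t_\kappa^2)\le\theta$. ∎

Fix an irrational algebraic $\beta\in(0,1/3)$ and apply Lemma 9 to $\theta=3\beta$. Let $M$ be a common denominator of the numbers $p_s(\ell,\ell')+p_s(\ell',\ell)$. Take consecutive continued-fraction convergents $a'/b'<\beta<a/b$, with $b'<b$ and $b$ large. They satisfy $ab'-a'b=1$ and $a-b\beta<b'\beta-a'$.

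For each colour $i$, designate the following types.

* The *reading type* $r_i$ is the first type lying wholly in colour $i-1$. The next $a-1$ types form its *core*. The next $|\Lambda|$ types are its *markers*, one for each $\ell\in\Lambda$.
* Among the last types lying wholly in colour $i+1$, take disjoint sets $C(i,s,\ell)$, each consisting of $M$ *counting types*.

As $b$ is large, the window of $r_i$ lies in colour $i-1$. Also, no type in $C(i,s,\ell)$ is in the window of a cell of colour $i$.

Fix $\ell_0\in\Lambda$. A vertex of counting type *shows* $\ell_0$. Any other vertex $x$ of colour $i$ *shows* $\ell$ if there is an edge $xyr$ in which $r$ has type $r_i$ and $y$ has the corresponding marker type for $\ell$.

Define $P_\beta$ by adding two kinds of forbidden configuration to $P(a,b)$.

**(F1)** An edge $xyr$, where $x$ is a non-counting vertex of colour $i$, $r$ has type $r_i$, and $y$ has neither a core type nor a marker type of $r_i$.

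**(F2)** Two vertices of colour $i$ showing $\ell$ and $\ell'$, with disjoint witnesses, that have common neighbours of more than $M(p_s(\ell,\ell')+p_s(\ell',\ell))$ different types in $C(i,s,\ell)\cup C(i,s,\ell')$.

This is a finite list of tripartite 3-graphs, and tripartite 3-graphs have density zero.

**Proposition 10.** *The number $\beta$ bounds $P_\beta$.*

*Proof.* Choose $c<\beta<c/(1-c)$ such that $0<a-bc<b'c-a'$. We verify the conditions of Lemma 4.

First, let $T$ be $c$-dense and let $g:D(T)\to\Gamma(a,b)$ be any homomorphism. Lemma 7, applied to its image, gives $a'/b'<c<p/|I'|\le a/b$. No fraction strictly between $a'/b'$ and $a/b$ has denominator at most $b$. Hence $|I'|=b$, and $g$ is onto.

With the weights inherited from $T$, every window has weight greater than $c$. The window weights sum to $a$, so each is less than $c+(a-bc)$. Also, $b'$ abutting windows cover one prescribed type $a'+1$ times and all others $a'$ times. So each type has weight greater than $b'c-a'$. Consequently,
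$$\text{a window with any one type removed has weight less than }c.\tag{6}$$
Thus $N(x,x)$ meets every type in the window of $g(x)$, in positive weight.

*Condition 1.* Use the notation of (3) and (4). From any $(x,r)$, we can follow arcs on which the step in (4) is $1$ until $g=b-1$. Along this walk $\tau-g$ is nondecreasing, and it ends nonpositive. We can also follow arcs with step $a$ until $g=0$. Now $\tau-g$ is nonincreasing, and it ends nonnegative. So $\tau(x,r)=g(x)$. Both type and colour depend only on $x$.

*Condition 2.* Give $S$ uniform weights. By (6), the types of $N(v,v)\cap S$ determine the type of $v$. Suppose $v$ has colour $i$ in one extension. Take $u\in S$ of colour $i+1$ and $z\in N(u,v)\cap S$. Then $z$ has colour $i$, and the edge $uvz$ forces colour $i$ on $v$ in every extension.

*Condition 3.* Suppose $|T|=n$ is large, $\delta(T)\ge(\beta+\varepsilon)n$, and $T$ has a valid map. Every type has $\Omega(n)$ vertices. By (6) and (F1), each non-counting vertex $x$ has $\Omega(n)$ marker neighbours with each vertex of its reading type. So it shows some label $\ell(x)$ with $\Omega(n^2)$ witnesses. Any two vertices then have disjoint witnesses. Put $\ell(x)=\ell_0$ for counting vertices.

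Choose a colour class $V_i$ of size at most $n/3$, and choose $s$ from Lemma 9 for its label distribution. Fix one vertex of each counting type. For $x\in V_i$ and $y$ of colour $i+1$, we have $N(x,y)\subseteq V_i$. Sum $|N(x,y)|$ over $x\in V_i$ and the fixed vertices $y$ with types in $C(i,s,\ell(x))$. By (F2),
$$M|V_i|(\beta+\varepsilon)n\le M\theta|V_i|^2+O(n)\le M|V_i|\beta n+O(n).$$
This is a contradiction. ∎

Call reading and counting cells *special*. Their total weight is $O(1/b)$, and every edge of a forbidden configuration involves one. A *clone set* in a hypergraph is a set all of whose permutations are automorphisms.

**Lemma 11.** *For every algebraic $\beta\in(0,1/3]$ there are a fixed $q$ and $n$-vertex 3-graphs that are $q$-valid for $P_\beta$ and have minimum codegree at least $(\beta-o(1))n$. Cell sizes are asymptotically proportional to their weights, and some non-special cell contains a clone set of size $\Omega(n)$.*

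*Proof.* For rational $\beta$, blow up the cells, split them into sufficiently small parts, and take all triples allowed by the template and the twin rule. Pairs within a part have codegree $(\beta-o(1))n$, and other pairs have more.

For irrational $\beta$, blow up the cells and assign labels $\ell(x)$ with distribution $\nu^*$ in each colour. Give counting vertices label $\ell_0$. Partition the vertices by cell and label, and start with all triples allowed by the template and the twin rule. Then make two deletions.

* For non-counting $x$ of colour $i$ and $r$ of type $r_i$, keep $xyr$ only if $y$ has a core type of $r_i$ or its marker type for $\ell(x)$.
* For each $s$ and each pair $x,x'$ of colour $i$, with labels $\ell,\ell'$, independently choose a random subset of $C(i,s,\ell)\cup C(i,s,\ell')$ of size exactly $M(p_s(\ell,\ell')+p_s(\ell',\ell))$. Give it marginals $p_s(\ell,\ell')$ on the first set and $p_s(\ell',\ell)$ on the second. Delete $xx'y$ when $y$ has an unchosen type from this union.

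The required distributions exist because a vector in $[0,1]^{2M}$ with integer sum is a convex combination of $0$–$1$ vectors with that sum. Each vertex shows only its own label, so there is no forbidden configuration.

By the placement of the special types, pairs within a part keep their whole window, of weight $a/b>\beta$. The pairs $x,r$ in the first deletion also keep $a$ types.

Now let $x$ have colour $i$ and let $y$ have a type in $C(i,s,\ell)$. If $\ell=\ell(x)$, their normalised codegree is $\theta/3-o(1)=\beta-o(1)$, by Lemma 9 and concentration. Otherwise it is at least $(1-\nu^*_\ell)/3-O(1/b)>\beta$. Every remaining pair has normalised codegree at least $1/3-O(1/b)>\beta$.

Finally, choose a set $A$ in one non-special part, forming a small fixed fraction $\eta$ of the vertices of its colour and label. Use the same random choices for all its vertices. Suppose the choice between $A$ and $x'$ has indicator vector $\chi$ and marginal vector $p$. Between $x'$ and the other vertices of that colour and label, use marginals $(p-\eta\chi)/(1-\eta)$. These are admissible for small $\eta$, and they preserve the asymptotic codegree bounds above. Now $A$ is a clone set. ∎

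### 4.3 Values between $1/3$ and $1/2$

Let $0<\beta<1/2$ and $\alpha=(1+\beta)/3$. Given $P_\beta$, form $P_\alpha$ from three equally weighted copies indexed by $\mathbb Z_3$, each retaining its forbidden configurations. Add all triples whose indices form a non-monochromatic edge of $\mathbf A$. Add all $\Rightarrow$-arcs from copy $i$ to copy $i+1$.

**Proposition 12.** *If $\beta$ bounds $P_\beta$, then $\alpha$ bounds $P_\alpha$.*

*Proof.* Given $q$, take $F'$ with $\gamma(F')\le\beta$ that is not $q$-valid for $P_\beta$. Let $Q$ be the scheme with template $\mathbf A$ and digraph $D(\mathbf A)$, in which monochromatic copies of $F'$ are forbidden. A 3-graph that is $q$-valid for $P_\alpha$ is $3$-valid for $Q$. So it suffices to verify Lemma 4 for $Q$. Take $c>\max(1/3,\beta)$ just below $\alpha$.

Condition 1 is Lemma 6.

For condition 2, all three colours occur in $S$. Otherwise some colour class is closed in $S$, and therefore contains $F'$. If $v$ could receive two colours, then all pairs in $S$ forming an edge with $v$ would have the same colour sum. Each colour would then contain a set $N(u,v)\cap S$, of size greater than $|S|/3$. This is impossible.

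For condition 3, let $V_i$ be the colour classes of a valid map on an $n$-vertex template $T$ with $\delta(T)\ge(\alpha+\varepsilon)n$. Neighbourhoods of pairs in $V_i$ lie in $V_i\cup V_{i+1}$, and $V_i$ is $F'$-free. So if $V_i\ne\emptyset$, then
$$(\alpha+\varepsilon)n\le\beta|V_i|+|V_{i+1}|+o(n).$$
In particular $V_{i+1}\ne\emptyset$. Summing the three inequalities contradicts $3\alpha=1+\beta$. ∎

Put $\Phi(x)=(1+x)/3$. Every $\alpha\in(0,1/2)$ has the form $\Phi^d(\beta)$ with $d\ge0$ and $\beta\in(0,1/3]$. So we have defined a scheme $P_\alpha$, bounded by $\alpha$, for every algebraic $\alpha\in(0,1/2)$.

Lemma 11 extends to these schemes. Take three copies of the previous 3-graph and add all non-monochromatic triples allowed by $\mathbf A$. Pairs within a copy have the required codegree, and other pairs have normalised codegree $2/3-o(1)$. This proves Theorem 1 for $k=3$ and $0<\alpha<1/2$.

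## 5. Higher uniformity

**Lemma 13.** *Let $k\ge4$, and let $F$ be a 3-graph with $\gamma(F)\le\alpha$. Suppose there are arbitrarily large $n$-vertex $k$-graphs with minimum codegree at least $(\alpha-o(1))n$, partitioned into a fixed number $M$ of ordered classes. Suppose also that, for every $(k-3)$-set $S$ within a class, every copy of $F$ in the link of $S$ meets an earlier class. Then some $k$-graph has codegree density $\alpha$.*

*Proof.* Let $F_0$ consist of $kM$ isolated vertices. Obtain $F_{j+1}$ from $F_j$ by placing $kM$ disjoint new copies of $F$ in the link of every $(k-3)$-subset of $V(F_j)$. Greedy embedding gives $\gamma(F_M)\le\alpha$.

Suppose $F_M$ embeds in one of the given $k$-graphs. Let $i_j$ be the earliest class containing at least $k-3$ vertices of $F_j$. By pigeonhole, $i_0$ exists and $i_{j+1}<i_j$. This gives $M+1$ different classes, a contradiction. ∎

Fix an algebraic $\alpha=\Phi^d(\beta)\in(0,1/2)$. Let $H$ be the 3-graph constructed for $P_\alpha$, with vertex set $V$. We measure subsets of $V$ as fractions of $|V|$ and suppress $o(1)$ terms. Let $A$ be a clone set of small measure $\delta$ in a non-special cell $w$.

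We also use a scheme $P^*=P_{\alpha^*}$, where $\alpha^*=\Phi^d(\beta^*)$ is rational. If $\beta$ is rational, take $\beta^*=\beta$. Otherwise take $\beta^*<\beta$ sufficiently close to $\beta$.

In the constructions below, the link of each relevant set $S$, with earlier classes deleted, is $q'$-valid for $P_\alpha$ or $P^*$, for a fixed $q'$. We can therefore apply Lemma 13 with $F$ the disjoint union of the two corresponding non-valid 3-graphs. Only the codegrees remain to be checked.

### 5.1 The case $k\ge5$

On $V\setminus A$, take the 3-graph $H^*$ constructed for $P^*$. Its parts are clone sets. The ordered classes are $A$, followed by these parts.

For a $k$-set $e$, let $C$ be the earliest class it meets. Make $e$ an edge if $|e\cap C|<k-3$. Otherwise delete $k-3$ of its vertices in $C$. Make $e$ an edge if the remaining triple belongs to $H$ when $C=A$, or to $H^*$ when $C\ne A$.

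Consider a $(k-1)$-set with earliest class $C$. If it has fewer than $k-3$ vertices in $C$, every vertex outside $C$ is a neighbour, giving normalised codegree at least $2/3$. Otherwise its normalised codegree is at least $\alpha$ when $C=A$, and at least $\delta+\alpha^*(1-\delta)\ge\alpha$ when $C\ne A$.

### 5.2 The case $k=4$

As in the constructions of Rödl and of Czygrinow and Nagle, the earliest vertex of a set will decide whether it is an edge.

Let $\mu$ be the weighting of $P^*$, and write $N^+$ for its $\Rightarrow$-out-neighbourhoods. Induction on $d$ gives the following.

* Every $uuu$ is an edge, and $\mu(N^+(u))=\alpha^*$.
* For every $v$, the cells $u$ such that $uuv$ is an edge have total weight $h$. Here $h=\Phi^d(2/3)$ if $\beta<1/3$, and $h=\Phi^d(1)$ if $\beta=1/3$. The same holds in $P_\alpha$.
* There is $\rho_0>\alpha$, independent of $\beta^*$, such that $h\ge\rho_0$ and $\mu(N(u,v))\ge\rho_0$ for all $u,v$.

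**Lemma 14.** *There are a set $D$ of cells of $P^*$ with $\mu(D)<h$, and a signed measure $\xi$ of total mass $-1$, such that*
$$\xi(N^+(u))+1_D(u)\ge\kappa>0\quad\text{for every }u.$$
*The constant $\kappa$, a positive lower bound on $h-\mu(D)$, and an upper bound on $|\xi(u)|/\mu(u)$ can be chosen uniformly as $\beta^*\to\beta$.*

*Proof.* For $d=0$, let $\xi$ be Lebesgue measure minus the uniform probability measures on $[0,\zeta]$ and on $[1/2,1/2+\zeta]$. Let $D$ consist of the cells whose windows meet one of these intervals. For small $\zeta$, no window meets both, so the left side is at least $\beta^*$. If $\beta<1/3$, then $\mu(D)\le2\beta+3\zeta<2/3$ for small $\zeta$ and a large denominator. If $\beta=1/3$, then $\mu(D)=2/3<1$.

For the inductive step, let $\mu',\xi',D',\kappa'$ be the previous data, and let $\alpha'<1/2$ be the previous out-weight. On copies $0,1,2$, use respectively
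$$\xi'+\tfrac{\kappa'}4\mu',\qquad-\tfrac{\kappa'}2\mu',\qquad\tfrac{\kappa'}4\mu'.$$
Let $D$ consist of $D'$ in copy $0$ and all of copy $2$. On the three copies, the left side is at least $\kappa'/2$, $\kappa'(1-2\alpha')/4$ and $\kappa'/4$ respectively. Finally, $\mu(D)=\Phi(\mu'(D'))$. ∎

Let $Y\subseteq V$ consist of the vertices whose cell $u$ is non-special and makes $uuw$ an edge of $P_\alpha$. By choosing the special cells to have small total weight, we ensure that the measure of $Y$ exceeds $\mu(D)$ by a fixed margin.

Choose $q$ so that $\rho=(1-3/q)\rho_0>\alpha$ and $3/q<\kappa/2$. Put $\sigma=\rho-\alpha$. Choose constants
$$1\gg\eta_1\gg\eta_0\gg\delta\gg\alpha-\alpha^*\ge0,$$
and then a large integer $m$.

**Classes.** After $A$, take classes $C_1,\dots,C_m$ partitioning $V\setminus A$. Each has measure at most $2/m$ and lies in one cell of $P_\alpha$. Let $t_i$ be the measure of $C_1\cup\dots\cup C_{i-1}$. Arrange that $\eta_0$ and $\eta_1$ occur among the $t_i$, and that all classes with $t_i<\eta_1$ lie in the cell $w$.

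**Labels.** For $j\ge i$, independently choose a cell $\lambda_i(j)$ of $P^*$. If $t_i\ge\eta_0$ or $t_j<\eta_1$, use the law $\mu$.

For each $i$ with $t_i<\eta_0$, choose the remaining laws so that their sum, weighted by class measures, is $(1-\eta_1)\mu+\delta\xi$, and so that classes outside $Y$ never receive labels in $D$. This is possible because the displayed measure is nonnegative and has the right total mass. Its mass outside $D$ is $1-\mu(D)-O(\eta_1)$, which exceeds the measure of $V\setminus Y$.

**Edges.** Let $H_i$ be the 3-graph on $C_i\cup\dots\cup C_m$ consisting of all triples allowed by $P^*$ and the twin rule, with labels $\lambda_i$ and with the classes as parts.

Each vertex $z$ independently chooses a random $q$-colouring of $V$. For $z\in C_i$, obtain $H_z$ from $H_i$ by adding all rainbow triples in later classes whose $\lambda_i$-labels form an edge of $P^*$. For $z\in A$, obtain $H_z$ from $H$ by adding all rainbow triples outside $A$ whose cells are non-special and form an edge of $P_\alpha$. Refining the parts by the colouring shows that each $H_z$ is $q'$-valid for a fixed $q'$.

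Make a 4-set $e$ an edge if $e\setminus\{z\}\in H_z$, where $z\in e$ lies in the earliest class met by $e$. The choice of $z$ does not matter, since its class is a clone set in $H$ or $H_i$ and the added triples avoid that class.

**Codegrees.** Triples meeting $A$ have normalised codegree at least $\alpha$. Consider another triple $zvv'$, whose earliest class is $C_i\ni z$, and put $t=t_i$. We estimate its expected normalised codegree.

Suppose $i'<i$ and $\lambda_{i'}(i)$ has law $\mu$. By the three properties of $P^*$ listed above, the $\lambda_{i'}$-labels of $z,v,v'$ form an edge with probability at least $\rho_0$. Hence $C_1,\dots,C_{i-1}$ contribute at least $\rho t$ if $t<\eta_1$, and at least $\rho(t-\eta_0)$ in general.

If $v,v'$ are in different classes, then $H_i$ contributes at least $\rho(1-t)-O(\delta)$. The total is at least $\rho-O(\eta_0)>\alpha$.

If $v,v'$ are in the same class, there are three cases.

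* If $t\ge\eta_1$, then $H_i$ contributes $\alpha^*(1-\delta-t)$. The total is at least $\alpha^*+\sigma\eta_1-\eta_0-\delta>\alpha$.
* If $\eta_0\le t<\eta_1$, the total is similarly at least $\alpha^*+\sigma\eta_0-\delta>\alpha$.
* If $t<\eta_0$, let $u$ be the $\lambda_i$-label of $v$ and $v'$. Then $H_i$ contributes $\alpha^*(1-t)+\delta\xi(N^+(u))$. When $u\in D$, we have $v,v'\in Y$ and $z$ lies in cell $w$, so $A$ contributes at least $(1-3/q)\delta$. By Lemma 14, the total is at least $\alpha^*+\kappa\delta/2>\alpha$.

These estimates hold up to $O(1/m)$. They involve $O(m^3)$ weighted sums of independent label variables, with weights $O(1/m)$. By Hoeffding's inequality, for large $m$ some fixed choice of labels preserves all the strict inequalities. A second application, as $|V|\to\infty$, handles the random colourings. Lemma 13 now proves Theorem 1 for $k=4$ and $0<\alpha<1/2$.

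## 6. Completing the proof

A single edge has density $0$, so Theorem 1 holds for all $k\ge3$ and $\alpha<1/2$. For the remaining values we use a known suspension construction; see [1] and [6, Section 3]. We include the short proof.

Let $\gamma(F)=\beta$ and put $\alpha=1/(2-\beta)$. Take $k-1$ disjoint copies of $F$. For each $(k-1)$-set $S$ of their vertices, add a new copy of $F$ and make $S\cup\{v\}$ an edge for every vertex $v$ of that copy. Call the result $F^+$.

Suppose $\delta_{k-1}(G)\ge(\alpha+\varepsilon)|G|$. Every neighbourhood of a $(k-1)$-set induces a $k$-graph of normalised minimum codegree at least $2-1/(\alpha+\varepsilon)>\beta$. Since also $\alpha\ge\beta$, we can embed $F^+$ greedily when $G$ is large.

Conversely, take an asymptotically extremal $F$-free $k$-graph on $\alpha n$ vertices. Add an independent set $I$ of size $(1-\alpha)n$ and all $k$-sets meeting both parts. The minimum codegree is $(\alpha-o(1))n$. Each copy of $F$ meets $I$, so a copy of $F^+$ would have one of its sets $S$ inside $I$. The copy of $F$ attached to $S$ would then avoid $I$, which is impossible.

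Thus $\gamma(F^+)=\alpha$. This operation increases $1/(1-\gamma)$ by exactly $1$. Every algebraic number in $[0,1)$ is therefore reached from an algebraic number in $[0,1/2)$ in finitely many steps. This proves Theorem 1. ∎
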